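# Ogg's conjecture for Drinfeld modular Jacobians of arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $q$ and every level $\mathfrak n$, the $\mathbb F_q(T)$-rational torsion subgroup of the Drinfeld modular Jacobian $J_0(\mathfrak n)$ is generated by rational cuspidal divisors. We also show that, away from $q-1$, the Shimura subgroup is the maximal étale $\mu$-type subgroup.

## 1. Introduction

Let $q$ be a power of a prime $p$, and put $A=\mathbb F_q[T]$ and $F=\mathbb F_q(T)$. For monic $\mathfrak n\in A$, let $Y_0(\mathfrak n)\subset X_0(\mathfrak n)$ be the affine and projective Drinfeld modular curves over $F$, and let $J_0(\mathfrak n)$ be the Jacobian. The classes of the $F$-rational cuspidal divisors of degree $0$ form a finite group $\mathcal C(\mathfrak n)$. The *generalized Ogg conjecture over function fields* asserts that $\mathcal C(\mathfrak n)=J_0(\mathfrak n)(F)_{\rm tors}$; see [AHP] and [Ho2, §1].

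To my knowledge, the best previous results are the following.

- Pál [Pá] proved the conjecture for prime $\mathfrak n$. Papikian and Wei [PW1] treated some composite levels of small degree.
- Papikian and Wei [PW2] proved its $\ell$-primary part for squarefree $\mathfrak n$ and $\ell\nmid q(q-1)$.
- Ho [Ho1] proved its $\ell$-primary part for prime power $\mathfrak n$ and $\ell\nmid q(q-1)$.

We remove all restrictions on $\mathfrak n$ and $\ell$.

**Theorem A.** *For all $q$ and $\mathfrak n$, the Picard group of the $F$-curve $Y_0(\mathfrak n)$ is torsion-free, and*
$$J_0(\mathfrak n)(F)_{\rm tors}=\mathcal C(\mathfrak n).$$

Let $\mathcal S(\mathfrak n)$ be the Shimura subgroup, that is, the group of geometric points in the kernel of $J_0(\mathfrak n)\to J_1(\mathfrak n)$. It lies in $\mathcal M(\mathfrak n)$, the maximal étale subgroup scheme of $J_0(\mathfrak n)$ with constant Cartier dual. Pál [Pá] proved that they are equal for prime $\mathfrak n$. For arbitrary level we obtain an analogue of Vatsal's theorem [Va].

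**Theorem B.** *Let $\varphi$ be the Frobenius of $\overline{\mathbb F}_q(T)/F$. Then*
$$(\varphi-1)\,J_0(\mathfrak n)(\overline{\mathbb F}_q(T))_{\rm tors}\subseteq\mathcal S(\mathfrak n).$$
*In particular $(q-1)\mathcal M(\mathfrak n)\subseteq \mathcal S(\mathfrak n)$, so the two groups have the same $\ell$-primary part for every $\ell\nmid q-1$.*

The method also proves a conjecture of Ho on modular units (Corollary 7.1).

**Method and credit.** In outline, our argument resembles the strategy of Yoo and Yu [YY] for cuspidal classes on the classical curve $X_0(N)$. They expand the function attached to a class of order $n$ as an explicit product and read its exponents modulo $n$. They then use rationality and distribution relations to show that only eta quotients survive.

We consider an arbitrary torsion class. The exponents now form a measure on $F_\infty/A$, and we show that only quotients of the functions $\Delta(\mathfrak dz)$, $\mathfrak d\mid\mathfrak n$, survive. Two new results handle the primes that were previously excluded.

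- For $\ell=p$, Theorem 4.2 classifies the measures with integral moments. It uses differentiation with respect to $T$.
- For $\ell\mid q-1$, Theorem 6.1 is a statement of "unbounded denominators" type. Its proof follows the plan of Calegari, Dimitrov and Tang [CDT], who play a dimension bound against the congruence subgroup property.

Over $\mathbb Q$, the generalized Ogg conjecture is proved in the recent preprint [RT], which also reports an announcement by Laurent. That work is not used here.

## 2. Background

Let $A_+$ be the set of monic polynomials; primes and levels are monic. Put $\pi=1/T$, $K=\mathbb F_q((\pi))$, $\mathcal O=\mathbb F_q[[\pi]]$ and $|T|=q$. Let $C$ be the completed algebraic closure of $K$. Let $\Omega=C\setminus K$, and write $\Omega_L$ for its structure as a rigid space over a finite extension $L$ of $K$. The symbol $\doteq$ means equality up to a nonzero constant.

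The entries of a matrix $\gamma$ are written $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Put
$$\Gamma_0(\mathfrak N)=\{\gamma\in GL_2(A):\mathfrak N\mid c\},\qquad \Gamma'(\mathfrak N)=\{\gamma\in\Gamma_0(\mathfrak N):\det\gamma=1,\ d\equiv1 \bmod \mathfrak N\}.$$
We abbreviate $X=X_0(\mathfrak n)$, $Y=Y_0(\mathfrak n)$ and $J=J_0(\mathfrak n)$. We use the following standard facts.

**(F1) The Carlitz exponential** [Ge2]. Fix $\lambda$ with $\lambda^{q-1}=-T$. There is $\tilde\pi\in\lambda T(1+\pi\mathcal O)$ such that the $\mathbb F_q$-linear function
$$e(z)=\tilde\pi z\prod_{0\ne a\in A}(1-z/a)$$
satisfies $e(Tz)=Te(z)+e(z)^q$. Thus $e(az)=\rho_a(e(z))$ for an additive polynomial $\rho_a$ over $A$, which is monic of degree $|a|$ if $a\in A_+$. The map $e$ is the quotient by $A$, and is defined over $K(\lambda)$. The parameter at the cusp $\infty$ is $t=1/e(z)$.

**(F2) Modular functions** [Ge1, Ge2]. The discriminant $\Delta$ of the lattice $Az+A$ is an invertible function on $\Omega_K$, of weight $q^2-1$ for $GL_2(A)$. There is a form $h$ of weight $q+1$ and character $\det^{-1}$ with $h^{q-1}\doteq\Delta$. The $j$-invariant is defined over $K$ and lies in $t^{1-q}A[[t]]^\times$.

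One has $F(X)=F(j(z),j(\mathfrak nz))$, and $\Omega\to Y$ is unramified outside $j=0$. For $\mathfrak d\mid\mathfrak n$, the function $\Delta_{\mathfrak d}(z)=\Delta(\mathfrak dz)$ satisfies $\Delta_{\mathfrak d}/\Delta\in C^\times F(X)^\times$.

**(F3) Cusps** [Ge4], [Ge5, §6]. The *height* of a cusp $a/c$, written in lowest terms, is $\gcd(c,\mathfrak n)$. The cusps are defined over $F^{\rm sep}$, and those of a given height form one Galois orbit. The cusps $0$ and $\infty$ are rational. Cuspidal divisors of degree $0$ have finite order in $J$.

**(F4) Eichler–Shimura** [Dr]. For a prime $\mathfrak p\nmid\mathfrak n$, the Jacobian $J$ has good reduction at $\mathfrak p$, and $T_{\mathfrak p}$ reduces to Frobenius plus Verschiebung.

**(F5) Units on $\Omega$** (van der Put; [FvdP, §2.7]). For a ring $R$, let $\mathrm{Meas}(R)$ be the group of finitely additive $R$-valued measures of total mass $0$ on the compact open subsets of $\mathbb P^1(K)$. Put $(\gamma^*\mu)(B)=\mu(\gamma B)$. For $L=C$ or a finite extension of $K$, there is an exact sequence
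$$1\to L^\times\to\mathcal O(\Omega_L)^\times\xrightarrow{\ r\ }\mathrm{Meas}(\mathbb Z)\to0 .$$
Here $r(z-y)=\delta_y-\delta_\infty$ and $r(u\circ\gamma)=\gamma^*r(u)$ for $\gamma\in GL_2(K)$. The map $r$ is continuous for uniform convergence on affinoids.

Every divisor on $\Omega_L$ is principal, by a Weierstrass product. For a closed point $x$ with $|x|\le1$ and minimal polynomial $m_x$, use the factor $m_x(z)/(z-y)^{\deg m_x}$ with $y\in K$ nearest to $x$. For $|x|>1$, do the same in the coordinate $1/z$.

**(F6) Amalgams and congruence subgroups** ([Se2, II.1.4], [Se1]). Let $\mathfrak p\nmid\mathfrak N$ be a prime and $\alpha=\mathrm{diag}(\mathfrak p,1)$. The group
$$\Gamma^*=\{\gamma\in SL_2(A[1/\mathfrak p]):c\equiv0,\ d\equiv1\bmod\mathfrak N\}$$
is the amalgam of $\Gamma'(\mathfrak N)$ and $\alpha^{-1}\Gamma'(\mathfrak N)\alpha$ over $\Gamma'(\mathfrak N)\cap\Gamma_0(\mathfrak p)$. Every finite-index subgroup of $\Gamma^*$ is a congruence subgroup.

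**Lemma 2.1.** *Let $\mathbb k$ be $\mathbb F_q$ or $\overline{\mathbb F}_q$. Suppose that $f\in \mathbb k(T)(X)^\times$ has order divisible by $n$ at every closed point of $Y_{\mathbb k(T)}$ with $j\neq0$. Then*
$$f\doteq t^i\,w\,g^n\qquad\text{with } i\in\mathbb Z,\quad w\in1+t\,\mathbb k[T][[t]],\quad g\in\operatorname{Frac}\mathbb k[T][[t]].$$

*Proof.* We have $t(\mathfrak nz)=1/\rho_{\mathfrak n}(1/t)\in tA[[t]]$. So (F2) puts $f$ in the fraction field of the factorial ring $\mathbb k[T][[t]]$.

Consider a prime element not associated to $t$ or to a prime of $\mathbb k[T]$. Its valuation $v$ vanishes on $\mathbb k(T)^\times$ and on $j$. The restriction of $v$ to the function field of $X_{\mathbb k(T)}$ is therefore zero, or an integer multiple of the valuation at a closed point with $j\ne0,\infty$. Hence $n\mid v(f)$. Factoring $f$ into primes gives the lemma. ∎

## 3. Measures

An element of $\mathrm{Meas}(R)$ is the same as a finitely additive measure on the compact open subsets of $K$. An $A$-invariant element is the same as a measure on $K/A\cong\pi\mathcal O$. We say that $\mu$ *has level* $\mathfrak N$ if it is $\Gamma_0(\mathfrak N)$-invariant.

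For an $A$-invariant $\mu$, an element $a\in A_+$ and a prime $\mathfrak p$, put
$$(V_a\mu)(B)=\mu(aB),\qquad (U_{\mathfrak p}\mu)(B)=\sum_{b\bmod\mathfrak p}\mu\big((B+b)/\mathfrak p\big),\qquad T_{\mathfrak p}=U_{\mathfrak p}+V_{\mathfrak p}.$$
Suppose that $\mu$ has level $\mathfrak N$. Then $V_a\mu$ has level $a\mathfrak N$. By the usual coset decompositions, $U_{\mathfrak p}\mu$ has level $\mathfrak N$ if $\mathfrak p\mid\mathfrak N$, and $T_{\mathfrak p}\mu$ has level $\mathfrak N$ otherwise.

The next lemma is a version of the Atkin–Lehner lemma.

**Lemma 3.1.** *Let $\nu$ have level $\mathfrak N$ and be invariant under translation by $\mathfrak p^{-1}A$.*

1. *If $\mathfrak p\mid\mathfrak N$, the unique $\nu'$ with $\nu=V_{\mathfrak p}\nu'$ has level $\mathfrak N/\mathfrak p$.*
2. *If $\mathfrak p\nmid\mathfrak N$, then $\nu$ is invariant under all translations by $K$.*

*Proof.* (1) The measure $\nu'=(\alpha^{-1})^*\nu$ is invariant under translations by $A$ and under $\{\gamma\in\Gamma_0(\mathfrak N/\mathfrak p):\mathfrak p\mid b\}$. These generate $\Gamma_0(\mathfrak N/\mathfrak p)$. Indeed, right multiplication by a translation achieves $\mathfrak p\nmid d$, and left multiplication by a translation then achieves $\mathfrak p\mid b$.

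(2) By (1) at level $\mathfrak{Np}$, the measure $\nu$ is also invariant under $\alpha^{-1}\Gamma_0(\mathfrak N)\alpha$. By (F6) it is invariant under translation by $A[1/\mathfrak p]$, which is dense in $K$. Finally, $y\mapsto\nu(B+y)$ is locally constant for each compact open $B\subset K$. ∎

For $y\in K$, let $\operatorname{res}(y)$ be the coefficient of $\pi$ in $y$. The pairing $\operatorname{res}(ay)$ identifies $K/A$ with the $\mathbb F_q$-dual of $A$. Fix a nontrivial additive character $\psi$ of $\mathbb F_q$ and put
$$\hat\mu(a)=\int_{K/A}\psi(\operatorname{res}(ay))\,d\mu(y)\in R\otimes\mathbb Z[\zeta_p]\qquad(a\in A).$$
If $\mu$ is $\mathbb F_q^\times$-invariant, then $\hat\mu(a)$ lies in $R$ and depends only on the ideal $(a)$. Fourier inversion holds if $p$ is invertible in $R$. We have
$$\widehat{U_{\mathfrak p}\mu}(a)=\hat\mu(\mathfrak pa),\qquad\widehat{V_{\mathfrak d}\mu}(a)=|\mathfrak d|\,\hat\mu(a/\mathfrak d),$$
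where $\hat\mu$ is zero outside $A$.

Let $H$ be the Haar measure with $H(\pi\mathcal O)=1$. For $a\in A_+$, let $\varepsilon_a$ be the counting measure of $a^{-1}A$. For a fixed ball $B$ and large $\deg a$, we have $\varepsilon_a(B)=|a|H(B)$. Hence every series $\sum_a c_a\varepsilon_a$ with coefficients in $\mathbb Z_p$ or $\mathbb F_q$ converges.

Put
$$\kappa=(q-1)(q^2-1),\qquad E=r(\Delta)/\kappa,\qquad\sigma(a)=\sum_{\mathfrak d\mid a,\ \mathfrak d\in A_+}|\mathfrak d| .$$
Then $V_{\mathfrak d}E=r(\Delta_{\mathfrak d})/\kappa$. The transformation law of $\Delta_{\mathfrak d}$ gives
$$\gamma^*V_{\mathfrak d}E=V_{\mathfrak d}E+\tfrac1{q-1}(\delta_{\gamma^{-1}\infty}-\delta_\infty)\qquad(\gamma\in\Gamma_0(\mathfrak d)).\tag{3.1}$$
The Fourier expansion of $E$ is due to Gekeler [Ge3]. We include the computation in our normalization.

**Lemma 3.2.** *We have $\hat E(0)=1/(1-q^2)$ and $\hat E(a)=\sigma(a)$ for $a\ne0$. Consequently $E=\sum_{a\in A_+}\varepsilon_a$ in $\mathrm{Meas}(\mathbb Z_p)$.*

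*Proof.* Put $\nu=r(\Delta)$. For $i\ge 1$, inversion maps $\pi^i\mathcal O$ onto the complement of $\pi^{1-i}\mathcal O$. So the identity $\Delta(1/z)=z^{q^2-1}\Delta(z)$ gives
$$-q^i\nu(\pi\mathcal O)=\nu(\pi^i\mathcal O)+q^2-1 .$$
Taking $i=1,2$, we find $\hat\nu(0)=\nu(\pi\mathcal O)=1-q$ and $\nu(\pi^2\mathcal O)=(q-1)(q^2-q-1)$. Therefore
$$\hat\nu(1)=\frac{q\nu(\pi^2\mathcal O)-\nu(\pi\mathcal O)}{q-1}=\kappa .$$

The function $\Delta(\mathfrak pz)\prod_b\Delta((z+b)/\mathfrak p)/\Delta(z)^{1+|\mathfrak p|}$ is a unit on the affine $j$-line, so it is constant. Thus $T_{\mathfrak p}E=(1+|\mathfrak p|)E$ for all $\mathfrak p$, which gives $\hat E(a)=\sigma(a)$.

The last assertion follows by comparing Fourier coefficients, since $\sum_{a\in A_+}|a|=1/(1-q^2)$ in $\mathbb Z_p$. ∎

## 4. Product expansions modulo $p$

In this section $L=K(\lambda)$, and $\partial$ is the continuous derivation of $L$ extending $d/dT$. Continuous functions $K/A\to L$ can be integrated against $\mathbb F_q$-valued measures, by Riemann sums.

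Call an $\mathbb F_q$-valued measure $\mu$ on $K/A$ **integral** if
$$\int e(y)^n\,d\mu(y)\in A\quad\text{and}\quad\int e(y)^n\,\partial(e(y))\,d\mu(y)\in A\qquad\text{for all }n\ge0 .$$

For a $\mathbb Z$-valued measure $\nu$ on $K/A$, put
$$u_\nu=\lim\prod_B\big(1-e(y_B)t\big)^{\nu(B)}\in1+tL[[t]].$$
The limit is over finer and finer partitions of $K/A$ into balls $B\ni y_B$. Let $\partial$ act on $L((t))$ coefficientwise. Then
$$-\frac1{u_\nu}\frac{du_\nu}{dt}=\sum_{n\ge0}t^n\!\int e^{n+1}d\nu,\qquad-\frac{\partial u_\nu}{u_\nu}=\sum_{n\ge0}t^{n+1}\!\int e^n\,\partial e\,d\nu .$$
Both derivations kill $p$-th powers. Hence
$$u_\nu\in(1+tA[[t]])\cdot L((t))^{\times p}\ \Longrightarrow\ \nu\bmod p\text{ is integral}.\tag{4.1}$$
For example, $u_{\varepsilon_a}=t^{|a|}\rho_a(1/t)\in 1+tA[t]$, so $\varepsilon_a$ is integral.

For a free module $M$ over an $\mathbb F_q$-algebra $R$, let $Q_k(M)$ be the degree $k$ part of $\operatorname{Sym}_R(M)/(v^q:v\in M)$.

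**Lemma 4.1.** *If $M$ has rank $m$ and $k=(q-1)m$, then $Q_k(M)$ is free of rank one, and $g\in\operatorname{End}M$ acts on it by $(\det g)^{q-1}$.*

*Proof.* If $v_1,\dots,v_m$ is a basis of $M$, then $\prod v_i^{q-1}$ is a basis of $Q_k(M)$. The scalar by which $g$ acts is a universal polynomial in the entries of $g$. This polynomial defines an algebraic character of $GL_m$ of degree $(q-1)m$, so it equals $\det^{q-1}$. ∎

**Theorem 4.2.** *Every integral measure is uniquely of the form $\sum_{a\in A_+}c_a\varepsilon_a$ with $c_a\in\mathbb F_q$.*

*Proof.* **Step 1: moments and uniqueness.** Identify $A^{\otimes k}$ with $\Pi=\mathbb F_q[x_1,\dots,x_k]$. The $k$-th *moment* of $\mu$ is the symmetric linear form on $\Pi$ given by
$$a_1\otimes\dots\otimes a_k\mapsto\int\prod_i\operatorname{res}(a_iy)\,d\mu(y).$$
The $0$-th moment is the mass of $K/A$. The moments determine $\mu$, because every locally constant function $K/A\to\mathbb F_q$ is a polynomial in the functions $\operatorname{res}(ay)$.

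The *depth* of $\mu\neq0$ is the least $k$ for which the $k$-th moment is nonzero. We call that moment the *leading moment*. It factors through $Q_k(A)$, since $\operatorname{res}(ay)^q=\operatorname{res}(ay)$.

The ring $\Pi$ acts on linear forms by $(s\phi)(\eta)=\phi(s\eta)$. Let $\Sigma\subset\Pi$ be the ring of symmetric polynomials. It is generated by the coefficients of
$$P(Z)=\prod_{i=1}^k(Z-x_i).$$
Multiplication by $P(Z)$ is the $k$-th tensor power of multiplication by $Z-T$ on $A[Z]$, so it descends to $Q_k$. Hence $\Sigma$ preserves the space of forms that factor through $Q_k(A)$.

Let $\deg a=m$ and $k=(q-1)m$. The sum over $\mathbb F_q^m$ of a polynomial of degree less than $k$ is zero, and the sum of $\prod y_i^{q-1}$ is $(-1)^m$. So $\varepsilon_a$ has depth $k$, and its leading moment $\phi_a$ spans the dual of the line $Q_k(A/a)$.

By Lemma 4.1, $P(Z)\phi_a=a(Z)^{q-1}\phi_a$. The $\phi_a$ with $\deg a=m$ thus have distinct systems of $\Sigma$-eigenvalues, and are linearly independent. Looking at the terms of least degree in a relation $\sum c_a\varepsilon_a=0$ now proves uniqueness.

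For existence it suffices to prove the following claim.

> If $\mu$ is integral of depth $k$, then $k=(q-1)m$ for an integer $m$, and the leading moment $\phi$ of $\mu$ is a linear combination of the $\phi_a$ with $\deg a=m$.

Given the claim, we subtract the corresponding combination of the $\varepsilon_a$. This preserves integrality and raises the depth, and we repeat. The claim is trivial for $k=0$, so assume $k\ge1$ and put $R=\Sigma/\operatorname{Ann}_\Sigma(\phi)$.

**Step 2: the first integrality condition.** Define polynomials $w_i$ by the Anderson–Thakur product
$$\sum_{i\ge0} w_i(x)\pi^i=\prod_{n\ge0}(1-x\pi^{q^n})^{-1}.$$
We claim that
$$e(y)=\lambda\sum_{i\ge0}\operatorname{res}\big(w_i(T)y\big)\pi^i\qquad(y\in K).\tag{4.2}$$
By (F1), $e(y)=\lambda\sum_{i\ge0} e_i(y)\pi^i$ with $e_i(y)\in\mathbb F_q$ and $e_0=\operatorname{res}$. The functional equation of $e$ says that $e_i(y)=e_{i/q}(y)+e_{i-1}(Ty)$ for $i\ge1$, where terms with nonintegral index are zero. The $w_i$ satisfy $w_0=1$ and $w_i=w_{i/q}+xw_{i-1}$. This proves (4.2).

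Write $W(\pi)=\prod_{i=1}^k\prod_{n\ge0}(1-x_i\pi^{q^n})^{-1}=\sum_is_i\pi^i$, with $s_i\in\Sigma$ and $s_0=1$. Define a linear map $\Phi$ on $\Pi$ by
$$\Phi(a_1\otimes\dots\otimes a_k)=\int\prod_ie(a_iy)\,d\mu(y).$$
It takes values in $A$, because $\mu$ is integral. By (4.2),
$$\Phi=\lambda^k\sum_i\pi^i\,(s_i\phi).$$
Since $\phi\ne0$, this forces $\lambda^k\in K$. So $k=(q-1)m$ and $\lambda^k=(-T)^m$. It also forces $s_i\phi=0$ for $i>m$.

Put $N(Z)=\sum_{i=0}^ms_iZ^{m-i}\in R[Z]$, a monic polynomial of degree $m$. The identity $W(\pi^q)=\prod_i(1-x_i\pi)\,W(\pi)$ becomes
$$N(Z^q)=P(Z)N(Z)\quad\text{in }R[Z].\tag{4.3}$$

**Step 3: the second integrality condition.** Define
$$\Psi(a_1\otimes\dots\otimes a_k)=\int\partial\big(e(a_1y)\big)\prod_{i\ge2}e(a_iy)\,d\mu(y).$$
Since $\partial(\rho_a(e))\in A[e]+A\,\partial e$, the map $\Psi$ takes values in $A$. We have $|e(y)|\le|\lambda|$ and $|\partial (e(y))|\le|\lambda|/q$, so these values have degree less than $m$. Write $\Psi=\sum_{i=0}^{m-1}T^i\Psi_i$ with linear forms $\Psi_i:\Pi\to\mathbb F_q$, and put $\Psi_{-1}=\Psi_m=0$.

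Differentiating the functional equation of $e$ gives $\partial(e(Ty))=e(y)+T\partial(e(y))$. Hence $\Phi(\eta)=\Psi(x_1\eta)-T\Psi(\eta)$. Comparing coefficients of $T^i$, we get
$$(-1)^ms_{m-i}\phi=x_1\Psi_i-\Psi_{i-1}\qquad(0\le i\le m).$$
Apply $x_1^i$ and sum over $i$. The right side telescopes, and so
$$\sum_{i=0}^m x_1^is_{m-i}\,\phi=0.\tag{4.4}$$

**Step 4: conclusion.** Define an $R$-linear map
$$\theta:R\otimes_{\mathbb F_q}\Pi\to\operatorname{Hom}_{\mathbb F_q}(R,\mathbb F_q),\qquad\theta(s\otimes\eta)(s')=\phi(ss'\eta).$$
Its image is a faithful $R$-module, by the definition of $R$. Also $\theta(1\otimes s\eta)=\theta(s\otimes\eta)$ for $s\in\Sigma$.

View $R\otimes\Pi$ as the $k$-th tensor power of $R[x]$ over $R$. By Step 1, $\theta$ factors through $Q_k(R[x])$. By (4.4) and symmetry, it factors through $Q_k(R[x]/N(x))$.

By Lemma 4.1, $1\otimes P(Z)$ acts on this last module by $\det(Z-x)^{q-1}=N(Z)^{q-1}$. Faithfulness therefore gives
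$$P(Z)=N(Z)^{q-1}\quad\text{in }R[Z].$$
In particular, the coefficients of $N$ generate $R$. By (4.3) we now have $N(Z^q)=N(Z)^q$, so each of these coefficients satisfies $s^q=s$. Hence $R$ is a finite product of copies of $\mathbb F_q$.

Let $\iota$ run over the primitive idempotents of $R$. In the factor $\iota R=\mathbb F_q$, the polynomial $N$ becomes some $a\in A_+$ of degree $m$. The form $\eta\mapsto\theta(\iota\otimes\eta)(1)$ factors through $Q_k(A/a)$, so it is a multiple of $\phi_a$. These forms sum to $\phi$, which proves the claim. ∎

## 5. The exponents of a torsion class

Let $\ell$ be any prime. Let $f\in F(X)^\times$ have divisor $\ell D$ on $Y$. By (F5), we can write $f=u_0G_0^\ell$ on $\Omega_K$, with $u_0$ a unit and $G_0$ meromorphic. Put
$$\mu_f=r(u_0)\bmod\ell\ \in\mathrm{Meas}(\mathbb F_\ell).$$
This is independent of the factorization. The construction turns products into sums and commutes with $GL_2(K)$. In particular, $\mu_f$ has level $\mathfrak n$.

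**Proposition 5.1.** *There are integers $b_{\mathfrak d}$, for $\mathfrak d\mid\mathfrak n$, such that $\sum b_{\mathfrak d}V_{\mathfrak d}E$ is $\mathbb Z_{(\ell)}$-valued and reduces to $\mu_f$.*

### Proof for $\ell=p$

We first show that $\mu_f$ is integral. Lift it, ball by ball, to a $\mathbb Z$-valued measure $\nu$ on $K/A$, and put $L=K(\lambda)$. The products $\prod_B(e(z)-e(y_B))^{\nu(B)}$ converge uniformly on affinoids to an $A$-invariant unit $u$ on $\Omega_L$. It satisfies $r(u)=\nu$ and has the expansion $t^{-\nu(K/A)}u_\nu$ at $\infty$.

By (F5), $f\doteq uG^p$ with $G$ meromorphic on $\Omega_L$. Since $p$-th roots are unique, $G$ is $A$-invariant. It therefore descends along $e$ over $L$, and has an expansion in $L((t))$. Comparing with Lemma 2.1 shows that $u_\nu\in(1+tA[[t]])L((t))^{\times p}$. By (4.1), $\mu_f$ is integral.

Theorem 4.2 now gives $\mu_f=\sum c_a\varepsilon_a$. By uniqueness, $c_a\in\mathbb F_p$.

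We claim that if any measure $\mu=\sum c_a\varepsilon_a$ with $c_a\in\mathbb F_p$ has level $\mathfrak N$, then
$$c_{\mathfrak pa}=c_a\quad\text{whenever }v_{\mathfrak p}(a)\ge v_{\mathfrak p}(\mathfrak N).$$
We use induction on $v_{\mathfrak p}(\mathfrak N)$. Note that $V_{\mathfrak p}\varepsilon_a=\varepsilon_{\mathfrak pa}$. Modulo $p$, the measure $U_{\mathfrak p}\varepsilon_a$ equals $\varepsilon_a$ if $\mathfrak p\nmid a$, and is zero otherwise.

- Suppose $\mathfrak p\nmid\mathfrak N$. Then $T_{\mathfrak p}\mu-\mu=\sum_a(c_a-c_{\mathfrak pa})\varepsilon_{\mathfrak pa}$ is translation invariant, by Lemma 3.1(2). Every ball is a disjoint union of $q$ translates of a smaller ball, so this measure is zero. Hence $c_a=c_{\mathfrak pa}$.
- Suppose $\mathfrak p\mid\mathfrak N$. Then $\mu-U_{\mathfrak p}\mu=V_{\mathfrak p}\sum_ac_{\mathfrak pa}\varepsilon_a$. By Lemma 3.1(1), $\sum_ac_{\mathfrak pa}\varepsilon_a$ has level $\mathfrak N/\mathfrak p$, and the induction hypothesis applies.

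So for $\mu_f$, the coefficient $c_a$ depends only on $\gcd(a,\mathfrak n)$. By Möbius inversion there are integers $b_{\mathfrak d}$ with $c_a\equiv\sum_{\mathfrak d\mid\gcd(a,\mathfrak n)}b_{\mathfrak d}$ modulo $p$. Lemma 3.2 gives $\mu_f\equiv\sum b_{\mathfrak d}V_{\mathfrak d}E$. ∎

### Proof for $\ell\ne p$

Write $\mu=\mu_f$.

**Step 1: good primes.** For $\mathfrak p\nmid\mathfrak n$, the correspondence $T_{\mathfrak p}$ is defined over $F$, has degree $1+|\mathfrak p|$, and preserves the heights of cusps. By (F3), the operator $\tau_{\mathfrak p}=T_{\mathfrak p}-1-|\mathfrak p|$ therefore kills all rational cuspidal divisors.

Again by (F3), the class of $D-(\deg D)\infty$ has some finite order $n$. Reduction is injective on the finite group $J(F)[n]$ at almost all primes. So (F4) shows that $\tau_{\mathfrak p}D$ is principal for almost all $\mathfrak p$. For such $\mathfrak p$, the function
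$$f(\mathfrak pz)\prod_{b\bmod\mathfrak p}f\big((z+b)/\mathfrak p\big)\Big/f(z)^{1+|\mathfrak p|}$$
has divisor $\ell\tau_{\mathfrak p}D$ on $X$. It is therefore a constant times an $\ell$-th power, and $T_{\mathfrak p}\mu=(1+|\mathfrak p|)\mu$.

Let $S$ be a finite set of at least two primes, containing the exceptional primes and those dividing $\mathfrak n$. If $s\in A_+$ is supported on $S$ and $a$ is prime to $S$, then
$$\hat\mu(sa)=\hat\mu(s)\sigma(a).\tag{5.1}$$

**Step 2: primes in $S$.** Fix $\mathfrak p\in S$ and put $\omega_{\mathfrak p}(Z)=(1-Z)(1-|\mathfrak p|Z)$. Let
$$E'=\prod_{\mathfrak q\in S\setminus\{\mathfrak p\}}(1-V_{\mathfrak q})(1-|\mathfrak q|^{-1}V_{\mathfrak q})E .$$
By (3.1), $E'$ has a level prime to $\mathfrak p$. Its coefficient $\hat E'(a)$ is $\sigma(a)$ if $a$ is prime to $S\setminus\{\mathfrak p\}$, and is zero otherwise. So $E'$ is $\mathbb Z[1/p]$-valued and can be reduced modulo $\ell$.

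Suppose that $\nu\in\mathrm{Meas}(\mathbb F_\ell)$ has a level of $\mathfrak p$-adic valuation $v$. Suppose also that $\hat\nu(\mathfrak p^ia)=\xi_i\hat E'(a)$ for all $i\ge0$ and all $a$ prime to $\mathfrak p$. We claim that
$$\omega_{\mathfrak p}(Z)\sum_i\xi_iZ^i\ \text{ is a polynomial of degree at most }v.\tag{5.2}$$
The Fourier coefficients of $\nu-\xi_0E'$ are supported on multiples of $\mathfrak p$, so Lemma 3.1 applies to it. If $v=0$, this difference is a multiple of $H$, and the series in (5.2) equals $\xi_0$. If $v>0$, it equals $V_{\mathfrak p}\nu'$, where $\nu'$ satisfies the same hypotheses with $v-1$ and some sequence $\xi_i'$. Since
$$\sum_i\xi_iZ^i=\xi_0/\omega_{\mathfrak p}(Z)+|\mathfrak p|Z\sum_i\xi'_iZ^i,$$
the claim follows by induction.

For $s$ supported on $S\setminus\{\mathfrak p\}$, apply (5.2) to
$$\nu=\prod_{\mathfrak q\in S\setminus\{\mathfrak p\}}(1-|\mathfrak q|^{-1}V_{\mathfrak q}U_{\mathfrak q})U_{\mathfrak q}^{v_{\mathfrak q}(s)}\mu .$$
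By (5.1), the hypotheses hold with $\xi_i=\hat\mu(s\mathfrak p^i)$ and $v=v_{\mathfrak p}(\mathfrak n)$. Doing this for every $\mathfrak p\in S$ shows that
$$\prod_{\mathfrak p\in S}\omega_{\mathfrak p}(Z_{\mathfrak p})\cdot\sum_{s\text{ supported on }S}\hat\mu(s)\prod_{\mathfrak p\in S}Z_{\mathfrak p}^{v_{\mathfrak p}(s)}$$
has degree at most $v_{\mathfrak p}(\mathfrak n)$ in each $Z_{\mathfrak p}$. Together with (5.1), this gives integers $b_{\mathfrak d}$ such that
$$\hat\mu(a)\equiv\sum_{\mathfrak d\mid\mathfrak n}b_{\mathfrak d}\,\widehat{V_{\mathfrak d}E}(a)\pmod\ell\qquad(a\ne0).$$

**Step 3: the constant term.** The measure $E^0=E-H/(1-q^2)$ has integer Fourier coefficients, so it is $\mathbb Z[1/p]$-valued. By Step 2, $\mu$ is the reduction of
$$\tilde\mu=\sum b_{\mathfrak d}V_{\mathfrak d}E^0+c_0H=\sum b_{\mathfrak d}V_{\mathfrak d}E+\frac{c_1}{1-q^2}H$$
for some integers $c_0$ and $c_1$.

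Let $\gamma=\left(\begin{smallmatrix}1&0\\\mathfrak n&1\end{smallmatrix}\right)$, and let $B$ be a small ball on which $|\mathfrak ny+1|=q^{-1}$. Then $H(\gamma B)=q^2H(B)$. By (3.1),
$$\tilde\mu(\gamma B)-\tilde\mu(B)=-c_1H(B).$$
Since $\mu$ is $\gamma$-invariant, $\ell$ divides $c_1$. So $\tilde\mu+c_1E^0=\sum b_{\mathfrak d}V_{\mathfrak d}E+c_1E$ also reduces to $\mu$, and it has the required form. ∎

## 6. Roots of modular functions have congruence characters

Put $\bar A=\overline{\mathbb F}_q[T]$. Consider the meromorphic functions $G$ on $\Omega$ such that
$$G^n\in C^\times\cdot\overline{\mathbb F}_q(T)(X_0(\mathfrak N))^\times\quad\text{for some }n\text{ prime to }p.$$
Each satisfies $G(\gamma z)=\chi(\gamma)G(z)$ for a character $\chi$ of $\Gamma_0(\mathfrak N)$. Let $\mathcal X(\mathfrak N)$ be the group of these characters. They have order prime to $p$, so they are trivial on unipotent matrices.

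**Theorem 6.1.** *Every $\chi\in\mathcal X(\mathfrak n)$ is trivial on $\Gamma'(\mathfrak n)$.*

We first bound $|\mathcal X(\mathfrak N)|$ by a power of $|\mathfrak N|$. We then show that a counterexample would produce too many characters at higher levels.

### A polynomial bound

For $y\in K$ and $k\in\mathbb Z$, let $v(y,k)$ be the vertex of the Bruhat–Tits tree given by the ball $y+\pi^k\mathcal O$. Its affinoid is
$$\{z:|z-y|=\operatorname{dist}(z,K)=q^{-k}\}.$$
For a nonzero holomorphic function $\phi$ on $\Omega$, let $L_\phi(v)$ be $\log_q\sup|\phi|$ on the affinoid of $v$. The function $L_\phi$ is subharmonic:
$$\sum_{v'\sim v}L_\phi(v')\ge(q+1)L_\phi(v).$$
Indeed, $\log|\phi|$ is convex along edges, and its outgoing slopes at $v$ sum to the number of zeros in the affinoid of $v$.

For $k\le0$, the product in (F1) shows that $t$ maps the affinoid of $v(0,k)$ onto the circle
$$\log_q|t|=-q^{1-k}/(q-1).\tag{6.1}$$
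It maps $\{z:\operatorname{dist}(z,K)\ge1\}$ onto the punctured disc bounded by the circle with $k=0$.

Fix $\mathfrak N$ of degree $N$, and put
$$\gamma=\begin{pmatrix}1&0\\\mathfrak N&1\end{pmatrix},\qquad k_0=2N+3,\qquad\delta=q^{-2N-2}.$$

**Lemma 6.2.** *Let $\phi=ct^m+\cdots$, with $c\ne0$, be holomorphic on $\Omega$ and invariant under $\gamma$ and under translations by $A$. Suppose that $L_\phi\le\beta$ at all vertices within distance $k_0$ of $v(0,0)$. Then*
$$\log_q|c|\le\beta-\delta\max(m,0).$$

*Proof.* Put
$$M_k=\int_{K/A}L_\phi(v(y,k))\,dH(y)+\frac{m\,q^{1-k}}{q-1}.$$
Subharmonicity gives $q(M_{k+1}-M_k)\ge M_k-M_{k-1}$. By (6.1), $M_k=\log_q|c|$ for $k\ll0$. Hence $M_k$ is nondecreasing, and $\log_q|c|\le M_{k_0}$. This proves the lemma for $m\le0$.

Let $m>0$. The maximum principle for $\phi/t^m$, together with (6.1), gives
$$L_\phi(v(0,-1))\le L_\phi(v(0,0))-mq\le\beta-mq .$$
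By invariance, the same bound holds at $\gamma v(y,-1)$ for every $y\in K$.

If $|y|=q^2$, then $\gamma v(y,-1)=v(\gamma y,k_0)$. As $y$ runs over the sphere $|y|=q^2$, the point $\gamma y$ runs over the sphere of radius $q^{-2N-2}$ about $1/\mathfrak N$. This sphere has Haar measure $(q-1)\delta$. Therefore
$$M_{k_0}\le\beta-mq(q-1)\delta+\frac{m\delta}{q-1}\le\beta-m\delta.\qquad∎$$

**Proposition 6.3.** *We have $|\mathcal X(\mathfrak N)|=O(|\mathfrak N|^4)$, with an implied constant depending only on $q$.*

*Proof.* Let $\chi\in\mathcal X(\mathfrak N)$ come from $G$, with $G^n\doteq f$ and $f$ defined over $\overline{\mathbb F}_q(T)$. Multiplying $G$ by an element of $\bar A[j]$, we may assume that $G$ is holomorphic on $\Omega$.

The orders of $f$ at geometric points with $j\ne0,\infty$ are divisible by $n$. They differ from the orders at the closed points below them by powers of $p$, so Lemma 2.1 applies. Since $G$ is $A$-invariant, the exponent $i$ in that lemma is divisible by $n$. Since $p\nmid n$, the series $w$ is an $n$-th power in $\bar A[[t]]$.

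After scaling, we therefore have $G\in\operatorname{Frac}\bar A[[t]]$. Now $G$ is integral over $\overline{\mathbb F}_q(T)[j]$, and the ring $\bar A[[t]][1/t]\otimes_{\bar A}\overline{\mathbb F}_q(T)$ is normal. After scaling again, we have $G\in\bar A[[t]][1/t]$.

Choose such functions $G_1,\dots,G_s$ for $s$ distinct characters. They are linearly independent over $C(j)$.

The vertices $v(0,-i)$, $i\ge0$, form a fundamental domain for $GL_2(A)$ [Se2, II.1.6]. By (6.1), $L_j(v(0,-i))=O(q^i)$. So there is a positive integer $\Lambda=O(q^{k_0})$ such that $L_j\le\Lambda$ within distance $k_0$ of $v(0,0)$.

For a large integer $n$, consider the $\overline{\mathbb F}_q$-span of the functions
$$T^aj^bG_i\qquad(0\le a<\Lambda n,\quad 0\le b<n,\quad 1\le i\le s).$$
It has dimension $s\Lambda n^2$. Lemma 6.2 applies to its nonzero elements with $\beta=2\Lambda n+O(1)$, where $O(1)$ is independent of $n$. Their leading terms $ct^m$ have $0\ne c\in\bar A$, so
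$$0\le\deg c\le\beta,\qquad-qn-O(1)\le m\le\beta/\delta .$$
Filtering by the order in $t$, we obtain
$$s\Lambda n^2\le(\beta+1)\big(\beta/\delta+qn+O(1)\big).$$
Letting $n\to\infty$ gives $s\le4\Lambda/\delta+2q=O(|\mathfrak N|^4)$. ∎

### Proof of Theorem 6.1

For a prime $\ell\ne p$, let $\mathcal Y(\mathfrak N)$ be the $\ell$-torsion in the group of restrictions of elements of $\mathcal X(\mathfrak N)$ to $\Gamma'(\mathfrak N)$. Suppose that the theorem fails. Then $\mathcal Y(\mathfrak n)\neq1$ for some $\ell$, which we fix.

**Step 1: raising the level.** Let $\mathfrak p\nmid\mathfrak N$ and $\chi_1,\chi_2\in\mathcal Y(\mathfrak N)$. Define a character of $\Gamma'(\mathfrak N)\cap\Gamma_0(\mathfrak p)$ by
$$\chi(\gamma)=\chi_1(\gamma)\,\chi_2(\alpha\gamma\alpha^{-1}).$$
Its restriction to $\Gamma'(\mathfrak{Np})$ lies in $\mathcal Y(\mathfrak{Np})$, as one sees from the function $G_1(z)G_2(\mathfrak pz)$.

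The map $(\chi_1,\chi_2)\mapsto\chi$ is injective, by Ihara's argument. If $\chi=1$, then (F6) glues $\chi_1$ and the conjugate of $\chi_2^{-1}$ to a character $\Gamma^*\to\mu_\ell$. Again by (F6), this character factors through the image of $\Gamma^*$ in $SL_2(A/\mathfrak m)$, for some multiple $\mathfrak m$ of $\mathfrak N$ prime to $\mathfrak p$. That image is a product of $p$-groups and groups $SL_2(A/\mathfrak q^i)$. It is generated by elements of $p$-power order, so $\chi_1=\chi_2=1$.

If $\chi$ is trivial on $\Gamma'(\mathfrak{Np})$, then $\chi(\gamma)=\xi(d)$ for a character $\xi:(A/\mathfrak p)^\times\to\mu_\ell$. The kernel of $\mathcal Y(\mathfrak N)^2\to\mathcal Y(\mathfrak{Np})$ thus has dimension at most one over $\mathbb F_\ell$. Hence
$$\dim\mathcal Y(\mathfrak{Np})-1\ge2\big(\dim\mathcal Y(\mathfrak N)-1\big).\tag{6.2}$$

**Step 2: for one prime $\mathfrak p\nmid\mathfrak n$, the kernel at level $\mathfrak n$ is trivial.** If $\ell\nmid q-1$, choose $\deg\mathfrak p\equiv1\bmod(\ell-1)$. Then $\ell\nmid|\mathfrak p|-1$, so $\xi=1$.

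If $\ell\mid q-1$, let $\zeta$ generate $\mathbb F_q^\times$. By Dirichlet's theorem for $A$, there is a prime $\mathfrak p\equiv1-\zeta^{-1}\bmod\mathfrak n$ of degree prime to $\ell$. Put $d=\zeta(1-\mathfrak p)$, so that $d\equiv1\bmod\mathfrak n$ and $d\equiv\zeta\bmod\mathfrak p$.

Choose $\gamma\in SL_2(A)$ with bottom row $(\mathfrak{np},d)$. Then $\alpha\gamma\alpha^{-1}$ has bottom row $(\mathfrak n,d)$. Since $\mathfrak{np}+\mathfrak n\zeta^{-1}d=\mathfrak n$, right multiplication by elementary matrices in $\Gamma'(\mathfrak n)$ performs the steps
$$(\mathfrak{np},d)\to(\mathfrak n,d)\to(\mathfrak n,1)\to(0,1).$$
So $\gamma$ and $\alpha\gamma\alpha^{-1}$ are both products of unipotent elements of $\Gamma'(\mathfrak n)$. Therefore $\xi(\zeta)=\chi(\gamma)=1$. Since $\ell\nmid\deg\mathfrak p$, the element $\zeta$ is not an $\ell$-th power modulo $\mathfrak p$. Hence $\xi=1$.

**Step 3: contradiction.** By Step 2, $\dim\mathcal Y(\mathfrak{np})\ge2$. Multiply $\mathfrak{np}$ by $s$ new primes of consecutive degrees. This gives a level $\mathfrak N$ of degree $O(s^2)$, and (6.2) gives $\dim\mathcal Y(\mathfrak N)>2^s$. But Proposition 6.3 gives $\dim\mathcal Y(\mathfrak N)=O(s^2)$. This is impossible for large $s$. ∎

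## 7. Proofs of the main theorems

Call a nonzero meromorphic function $G$ on $\Omega$ a *radical* of level $\mathfrak N$, weight $k\in\mathbb Z$, character $\chi:\Gamma_0(\mathfrak N)\to\mathbb F_q^\times$ and exponent $n$ if
$$G(\gamma z)=\chi(\gamma)(cz+d)^kG(z)\quad\text{and}\quad(G^{q^2-1}/\Delta^k)^n\in C^\times F(X_0(\mathfrak N))^\times .$$
Products and quotients of radicals are radicals. The forms $\Delta$ and $h$ are radicals of exponent $1$ with no zeros or poles on $\Omega$.

Let $e_z$ be the exponential function of the lattice $Az+A$. For a prime $\mathfrak p$, put
$$\Theta_{\mathfrak p}(z)=\prod_{b\in A_+,\ \deg b<\deg\mathfrak p}e_z(b/\mathfrak p)^{-1}.$$
This is a product of weight one Eisenstein series with no zeros on $\Omega$. For $\gamma\in\Gamma_0(\mathfrak p)$ we have $e_{\gamma z}(b/\mathfrak p)=(cz+d)^{-1}e_z(db/\mathfrak p)$. By Gauss's lemma, $\Theta_{\mathfrak p}$ has weight $k=(|\mathfrak p|-1)/(q-1)$ and character $\gamma\mapsto d^{-k}\bmod\mathfrak p$. The divisor of $\Theta_{\mathfrak p}^{q^2-1}/\Delta^k$ on $X_0(\mathfrak p)$ is supported on its two cusps, which are rational. So $\Theta_{\mathfrak p}$ is a radical of exponent $1$.

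### Proof of Theorem A

Let $\ell$ be a prime, and let $D$ be a divisor on $Y$ with $\ell D=\operatorname{div}_Y f$ for some $f\in F(X)^\times$. We must show that $D$ is principal on $Y$. Moving $D$ in its class, we may assume that it avoids $j=0$.

**Step 1: extracting a root.** Take $b_{\mathfrak d}$ as in Proposition 5.1. Write $\kappa=\ell^i\kappa'$ with $\ell\nmid\kappa'$. Multiplying all $b_{\mathfrak d}$ by an integer congruent to $1$ modulo $\ell$, we may assume that $b_{\mathfrak d}=\kappa'n_{\mathfrak d}$ with $n_{\mathfrak d}\in\mathbb Z$. Then
$$\sum b_{\mathfrak d}V_{\mathfrak d}E=\ell^{-i}\,r\Big(\prod\Delta_{\mathfrak d}^{n_{\mathfrak d}}\Big)$$
is $\mathbb Z$-valued and reduces to $\mu_f$. By (F5), there is a meromorphic function $G$ on $\Omega_K$ with
$$G^{\ell^{i+1}}\doteq f^{\ell^i}\prod\Delta_{\mathfrak d}^{-n_{\mathfrak d}} .$$
The divisor of $G$ is the pullback of $D$.

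For $\gamma\in\Gamma_0(\mathfrak n)$, the $\ell^{i+1}$-th power of the unit $G(\gamma z)/G(z)$ is $(cz+d)^{-(q^2-1)\sum n_{\mathfrak d}}$. Applying $r$ for some $\gamma$ with $c\ne0$ shows that $k=-(q^2-1)\sum n_{\mathfrak d}/\ell^{i+1}$ is an integer. Thus
$$G(\gamma z)=\chi(\gamma)(cz+d)^kG(z),$$
where $\chi(\gamma)$ is an $\ell^{i+1}$-th root of unity in $K$, and so lies in $\mathbb F_q^\times$. Hence $G$ is a radical of exponent $\ell^{i+1}$.

**Step 2: removing the character.** If $\ell=p$, then $\chi=1$. Suppose that $\ell\ne p$.

The function $G\Theta_T^{-k}$ is a radical of level $\mathfrak nT$ and weight $0$, with exponent prime to $p$. By Theorem 6.1, $\chi$ is trivial on $\Gamma'(\mathfrak nT)$. The image of $\Gamma'(\mathfrak n)$ in $SL_2(A/\mathfrak nT)$ is generated by elements of $p$-power order, so $\chi$ is trivial on $\Gamma'(\mathfrak n)$.

Thus $\chi$ factors through $(\det,d):\Gamma_0(\mathfrak n)\to\mathbb F_q^\times\times(A/\mathfrak n)^\times$. The $\mathbb F_q^\times$-valued characters of this product are generated by the characters of $h$ and of the $\Theta_{\mathfrak p}$ with $\mathfrak p\mid\mathfrak n$. Multiplying $G$ by powers of these units, we may assume that $\chi=1$. We still write $k$ for the weight.

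**Step 3: removing the weight.** The scalar matrices show that $q-1$ divides $k$.

Suppose that some prime $\mathfrak p\mid\mathfrak n$ has odd degree. The units $\Theta_{\mathfrak p}^{q-1}$ and $\Delta$ have trivial character. Their weights $|\mathfrak p|-1$ and $q^2-1$ have greatest common divisor $q-1$. Multiplying $G$ by powers of them, we reach $k=0$.

Otherwise, every prime dividing $\mathfrak n$ has even degree. An element of order $q^2-1$ in $GL_2(\mathbb F_q)$ then fixes a point of $\mathbb P^1(A/\mathfrak n)$, by Hensel's lemma. So it has a $GL_2(A)$-conjugate $\gamma\in\Gamma_0(\mathfrak n)$. This $\gamma$ fixes a point $z_0\in\Omega$ with $j(z_0)=0$, and $cz_0+d$ is an eigenvalue of $\gamma$, of order $q^2-1$. Since $G(z_0)\ne0,\infty$, we conclude that $q^2-1$ divides $k$. Multiplying $G$ by a power of $\Delta$, we again reach $k=0$.

**Step 4: descent.** Now $G$ is $\Gamma_0(\mathfrak n)$-invariant, and a power of $G$ lies in $C^\times F(X)^\times$. So $G\in C(X)$, and $\operatorname{div}G=D+Z$ with $Z$ cuspidal. A nonzero multiple of $Z$ is $F$-rational. Since the cusps are defined over $F^{\rm sep}$, the divisor $Z$ is itself $F$-rational.

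The map $\operatorname{Pic}X\to\operatorname{Pic}X_C$ is injective, so $D+Z$ is principal over $F$. Hence $D$ is principal on $Y$. This proves that $\operatorname{Pic}Y$ is torsion-free.

Finally, $J(F)=\operatorname{Pic}^0X$, because $X$ has a rational cusp. A torsion class restricts to zero in $\operatorname{Pic}Y$, so it is represented by a rational cuspidal divisor. The reverse inclusion is part of (F3). ∎

### Proof of Theorem B

Let $P\in J(\mathbb k(T))$ have order $n$, where $\mathbb k/\mathbb F_q$ is finite. Represent $P$ by a divisor $D$ over $\mathbb k(T)$ that avoids the cusps, and write $nD=\operatorname{div}f$.

Put $L=\mathbb kK$ and write $f=uG_0^n$ on $\Omega_L$, with $u$ a unit. By (F5) over $K$ and over $L$, the unit $u$ is a constant times a unit defined over $K$. Hence
$$f^\varphi/f\doteq G^n,\qquad\text{where }G=G_0^\varphi/G_0 .$$

The function $G$ transforms under $\Gamma_0(\mathfrak n)$ by a character $\chi$. Its order $n'$ is prime to $p$, since its values are roots of unity in $C$. The function $G^{n'}\in C(X)$ has the $\mathbb k(T)$-rational divisor $n'(D^\varphi-D)$, so $\chi\in\mathcal X(\mathfrak n)$. By Theorem 6.1, $\chi$ is trivial on $\Gamma'(\mathfrak n)$.

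The character $\chi$ is also trivial on diagonal matrices, because $G$ has a finite nonzero value at $\infty$. These matrices and $\Gamma'(\mathfrak n)$ generate a group containing $\Gamma_1(\mathfrak n)$. So $G$ is a function on $X_1(\mathfrak n)$ whose divisor is the pullback of $D^\varphi-D$. This says that $(\varphi-1)P\in\mathcal S(\mathfrak n)$.

The points of $\mathcal M(\mathfrak n)$ are defined over $\overline{\mathbb F}_q(T)$, and $\varphi$ acts on them as multiplication by $q$. This gives the last assertion. ∎

We end with Conjecture 1.5 of [Ho2]. That paper proves it for prime powers and for products of two primes, and reports that G.-T. Chen proved it for squarefree level.

**Corollary 7.1.** *If $\prod_{\mathfrak d\mid\mathfrak n}\Delta_{\mathfrak d}^{n_{\mathfrak d}}$ is a $k$-th power in $\mathcal O(\Omega)^\times$, then $k$ divides $(q-1)(q^2-1)n_{\mathfrak d}$ for every $\mathfrak d$.*

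*Proof.* Put $b_{\mathfrak d}=\kappa n_{\mathfrak d}/k$. The measure $\sum b_{\mathfrak d}V_{\mathfrak d}E$ is $\mathbb Z$-valued. For $a\mid\mathfrak n$, its Fourier coefficient $\sum_{\mathfrak d\mid a}b_{\mathfrak d}|\mathfrak d|\sigma(a/\mathfrak d)$ is therefore an integer. By induction on the degree, $b_{\mathfrak d}\in\mathbb Z[1/p]$.

By Lemma 3.2 and the uniqueness in Theorem 4.2, the measures $V_{\mathfrak d}E$ are linearly independent modulo $p$. So $b_{\mathfrak d}\in\mathbb Z_{(p)}$ as well. ∎
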